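\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{eg}[df]{Example}
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{pp}[df]{Proposition}
\newtheorem{co}[df]{Corollary}
\newtheorem{lm}[df]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\numberwithin{equation}{section}

\newcommand{\V}{\mathbb V}
\newcommand{\U}{\mathbb U}
\newcommand{\M}{\mathbb M}
\newcommand{\W}{\mathbb W}
\newcommand{\X}{\mathbb X}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Cb}{\mathbb C}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Pb}{\mathbb P}
\newcommand{\id}{\mathbf 1}
\newcommand{\cbf}{\mathbf c}
\newcommand{\im}{\mathbf i}
\newcommand{\mc}{\mathcal}
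\newcommand{\Ds}{\mathsf D}
\newcommand{\bk}[1]{\langle #1\rangle}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Lie}{Lie}

\title{Reconstruction of Rational Conformal Field Theories\\ from Partition Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Friedan and Shenker proposed that a conformal field theory can be recovered from its partition functions on closed Riemann surfaces. We prove this for every strongly rational vertex operator algebra $\V$, unitary or not. Among all self-dual vertex operator algebras of CFT type, $\V$ is determined by its vacuum partition function in one sufficiently large genus. In particular, this single series determines the modular tensor category of $\V$. We deduce a reconstruction theorem for rational full conformal field theories, and give a non-rational counterexample. The main step is to show that $\V$ has no non-trivial degeneration, by inserting a filtration of $\V$ into sewn conformal blocks.
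\end{abstract}

\section*{Introduction}

Sewing assembles conformal blocks of higher genus from those of genus zero. For a $C_2$-cofinite vertex operator algebra (VOA), Gui proved that the resulting series converge \cite{Gui24}. If the VOA is also rational, they account for all conformal blocks \cite{DGT24}. A strongly rational VOA thus gives rise to holomorphic functions of the moduli of Riemann surfaces. This article shows that no information is lost on the way.

\subsection*{Reconstruction conjecture}

All our VOAs are of CFT type and self-dual, with invariant form $(\cdot,\cdot)$ normalized by $(\id,\id)=1$. Such a VOA is \textbf{strongly rational} if it is rational and $C_2$-cofinite. For dual bases $e_\alpha,e^\alpha$ of the weight $n$ subspace $\V(n)$, put $\Omega_n(w,z)=\sum_\alpha Y(e_\alpha,w)Y(e^\alpha,z)$. The genus $g$ \textbf{partition function} of $\V$ is
\begin{align*}
Z_{\V,g}=\sum_{n_1,\dots,n_g\geq0}\big(\id,\Omega_{n_1}(w_1,z_1)\cdots\Omega_{n_g}(w_g,z_g)\id\big)\,q_1^{n_1}\cdots q_g^{n_g}.
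\end{align*}
Its coefficients are rational functions of the $w_j,z_j$. It is the vacuum correlation function of $\Pb^1$, sewn along $(\zeta-w_j)(\zeta'-z_j)=q_j$ (cf.\ \cite{GV09,CC26}).

Friedan and Shenker \cite{FS87} argued that a conformal field theory (CFT) is determined by its partition functions. Segal recorded this as a conjecture \cite[p.~457]{Seg04}. Carpi and Codogni stated it for VOAs \cite[Conj.~1.3]{CC26}: if $Z_{\U,g}=Z_{\V,g}$ for all $g$, then $\U\simeq\V$. They noted that further hypotheses might be needed, and Example \ref{counter} shows that some are. Our main result is that rationality suffices.

\begin{mthm}\label{A}
Let $\V$ be a strongly rational VOA. There is a genus $g$ such that every self-dual VOA $\U$ of CFT type with $Z_{\U,g}=Z_{\V,g}$ is isomorphic to $\V$.
\end{mthm}

We stress three points.
\begin{enumerate}
\item[(a)] There is no positivity assumption. The modules of $\V$ may have negative conformal weights and negative quantum dimensions.
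\item[(b)] The tensor category of $\V$ is arbitrary, and $Z_{\V,g}$ is only one conformal block out of many. The modules, their braiding and all other conformal blocks are recovered from it.
\item[(c)] No finiteness condition is imposed on $\U$.
\end{enumerate}

The conjecture was first made for full theories, which have both holomorphic and antiholomorphic fields. For these we obtain the following. The definitions are in Section \ref{full}.

\begin{mthm}\label{B}
Consider rational full CFTs in which all fields of weight $(h,0)$ or $(0,\bar h)$ lie in the chiral algebras. Two such theories with the same partition functions in all genera are isomorphic.
\end{mthm}

We do not know whether Theorem \ref{A} holds for $C_2$-cofinite VOAs that are not rational, or whether the hypothesis on weights in Theorem \ref{B} can be dropped.

\subsection*{History of the problem}

Gaberdiel and Volpato used partition functions of low genus to distinguish holomorphic theories of small central charge \cite{GV09}. Codogni and Shepherd-Barron showed that positive definite even unimodular lattices are distinguished by their theta series on Jacobians \cite{CSB14}. For unitary $\V$, Carpi and Codogni recovered from the partition functions a subalgebra of $\V$, together with $\V$ as a module over it \cite{CC26}. They also settled the cases of holomorphic lattice VOAs and of the Schellekens VOAs. McNamara and Wang obtained a general reconstruction theorem for unitary quantum field theories, which includes the unitary case of the conjecture \cite{MW26}. The general results among these rest on positivity.

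\subsection*{Idea of the proof}

The coefficients of $Z_{\V,g}$ encode the complete contractions of the structure constants of $\V$. As for vertex models in combinatorics \cite{DGLRS12}, such contractions determine the closed orbit in the closure of an orbit of an orthogonal group. Unitarity makes the orbit itself closed. In general, by the Hilbert--Mumford criterion, one has to control filtrations of $\V$ that respect the products and the form. We call these admissible.

\begin{mthm}\label{C}
Every admissible filtration of a strongly rational VOA is the filtration by eigenvalues of the zero mode of a weight one vector.
\end{mthm}

Han proved that derivations of such VOAs are inner \cite{Han26a,Han26b}. This covers filtrations that already come from gradings. It cannot be applied to the associated graded algebra of a general filtration, which is not known to be rational, $C_2$-cofinite, or even finitely generated.

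Instead we work on Riemann surfaces. We first extend the filtration to all modules in such a way that every conformal block respects it. The key lemma is modelled on the rigidity arguments of Huang and McRae \cite{Hua08,McR21}, and the last step is Ocneanu rigidity \cite{ENO05}. We can then cut a surface along a closed curve, insert the degree operator, and sew again. The result depends only on the isotopy class of the curve. In physical language it is a topological line, and one expects a Noether current at its end points.

To find the current, we run the line through a handle with feet $x_1,x_2$ and average over the twist of the handle. Three such lines bound a pair of pants in a surface of genus two. This gives a relation
\begin{align*}
\Lambda_{12}(x_1,x_2)+\Lambda_{23}(x_2,x_3)+\Lambda_{31}(x_3,x_1)=0.
\end{align*}
Hence $\partial_{x_1}\Lambda_{12}$ depends on $x_1$ alone. It is the desired current.

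\subsection*{Outline}

Section \ref{prelim} collects the results that we quote. Sections \ref{filt} and \ref{tensor} extend a filtration of $\V$ to its modules. Section \ref{lines} constructs the line operators, using estimates proved in Appendix \ref{est}. Theorem \ref{C} is proved in Section \ref{current}. Section \ref{orbits} contains the invariant theory, and Sections \ref{recon} and \ref{full} prove Theorems \ref{A} and \ref{B}.

\section{Modules and conformal blocks}\label{prelim}

We write $\cbf$ for the conformal vector, $\V^{\leq n}=\bigoplus_{k\leq n}\V(k)$, and $Y(a,z)=\sum_k a_{(k)}z^{-k-1}$. The mode $a_m=a_{(m+\wt a-1)}$ lowers weights by $m$, and is extended linearly to inhomogeneous $a$. Its adjoint is $(\theta a)_{-m}$, where $\theta=e^{L_1}(-1)^{L_0}$. Self-duality implies $L_1\V(1)=0$.

Until the end of Section \ref{current}, and in the appendix, $\V$ is strongly rational. A module means a finite direct sum of irreducible modules. The irreducible ones are $\M_0=\V,\M_1,\M_2,\dots$. The weight spaces of a module $\W$ are $\W_{[h]}$, and $\W'$ is its contragredient. For irreducible $\M$, we write $\M(n)$ for the subspace at \textbf{level} $n$ above the lowest weight, and $\Omega_{\M,n}\in\M(n)\otimes\M'(n)$ for the canonical tensor.

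\begin{thm}[\cite{GN03,Miy04}; see {\cite[Thm.~7.1]{Gui24}}]\label{span}
There are constants $d\geq2$ and $C$ with the following property. Let $\E$ be a homogeneous basis of $\V(1)\oplus\dots\oplus\V(d)$. If $\M$ is irreducible and $0\neq w\in\M(0)$, then $\M(n)$ is spanned by vectors
\begin{align*}
a^1_{(k_1)}\cdots a^r_{(k_r)}w\qquad(a^j\in\E,\quad k_1<\dots<k_r,\quad r\leq C(\sqrt n+1)).
\end{align*}
\end{thm}

The bound on $r$ follows from the strict monotonicity of the indices, since $k_r$ is bounded above. Counting these vectors gives $\dim\M(n)=e^{o(n)}$. For $\M=\V$ all the $k_j$ are negative. We fix $d$ and $\E$.

We use conformal blocks, the sheaves $\mathscr V^{\leq n}$ and the coordinate change operators $\mc U(\rho)$ as in \cite{Gui24}. Adding a marked point that carries $\V$, and inserting $\id$ there, does not change conformal blocks (propagation of vacua). We do this without comment whenever a connected component needs a further marked point.

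Suppose that two marked points of a family of compact Riemann surfaces carry $\M$ and $\M'$. Suppose that their local coordinates $\xi,\varpi$ map disjoint neighborhoods, free of other marked points, onto discs of radii $r,\rho$. The \textbf{sewing} of a conformal block $\psi$ along $\xi\varpi=q$ is
\begin{align*}
\mc S\psi(w)=\sum_{n\geq0}q^n\,\psi(w\otimes\Omega_{\M,n}).
\end{align*}

\begin{thm}\label{sew}
\begin{enumerate}
\item[(a)] \cite[Thms.~11.3, 13.1]{Gui24} The series $\mc S\psi$ converges absolutely and locally uniformly for $|q|<r\rho$. For $q\neq0$ it is a conformal block on the sewn surface. The same holds for simultaneous sewing along several pairs of points.
\item[(b)] \cite{DGT24}, \cite[Thm.~12.1, Rem.~6.5]{Gui24} The spaces of conformal blocks form holomorphic vector bundles. For $0<|q|<r\rho$, every conformal block on the sewn surface is uniquely of the form $\sum_i\mc S\psi_i$, where $\psi_i$ has $\M_i,\M_i'$ at the sewing points.
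\end{enumerate}
\end{thm}

Put $\chi_i(v,\tau)=\Tr_{\M_i}v_0\,e^{2\pi\im\tau(L_0-c/24)}$ and $L[0]=L_0+\frac12L_1-\frac16L_2+\cdots$, as in \cite{Zhu96}.

\begin{thm}\label{modular}
\begin{enumerate}
\item[(a)] \cite{Zhu96,DLM00} The conformal weights are rational. There is a matrix $S$ such that $\chi_i(v,-1/\tau)=\tau^k\sum_jS_{ij}\chi_j(v,\tau)$ whenever $L[0]v=kv$.
\item[(b)] \cite{Hua05,Hua08} The modules form a modular tensor category $\mc C$. Its associativity and braiding are given by analytic continuation of products of intertwining operators. The dual of $\W$ is $\W'$. The dimensions $d_j=\dim_{\mc C}\M_j$ are non-zero and satisfy $S_{0j}=d_jS_{00}$.
\end{enumerate}
\end{thm}

\section{Filtrations}\label{filt}

Consider a graded vector space with finite-dimensional homogeneous subspaces. A \textbf{filtration} of it is a family of subspaces
\begin{align*}
F^s=\bigoplus_{t\geq s}\ker(D-t)\qquad(s\in\Rb),
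\end{align*}
where $D$ preserves the grading and is diagonalizable with real eigenvalues. Any such $D$ is called a \textbf{splitting}. Put $F^{>s}=\bigcup_{t>s}F^t$. An operator is \textbf{raising} if it maps each $F^s$ into $F^{>s}$. Two splittings differ by a raising operator.

Graded duals are filtered by $-D^{\mathrm t}$, and tensor products by $D\otimes1+1\otimes D$. A linear map is \textbf{filtered} if it maps each $F^s$ into $F^s$. We place $\Cb$ in degree $0$, so a linear functional is filtered exactly when it vanishes on $F^{>0}$.

Suppose that a decreasing family of graded subspaces $F^s$ is, on each homogeneous subspace, everything for $s\ll0$ and zero for $s\gg0$. Then $\bigcap_{t<s}F^t$ is a filtration, the \textbf{regularization} of the family. Filtered multilinear maps stay filtered after regularization.

\begin{df}
A filtration of $\V$ is \textbf{admissible} if $(F^s)^\perp=F^{>-s}$ and all products $a\otimes b\mapsto a_{(k)}b$ are filtered. A \textbf{filtered module} is a module $\W$ with a filtration for which all the maps $a\otimes w\map s_{\phantom{.}}\hspace{-1.2em}\mapsto a_{(k)}w$ are filtered.
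\end{df}

Until the end of Section \ref{current} we fix an admissible filtration of $\V$. The vacuum has degree $0$. So $L_{-1}a=a_{(-2)}\id$ is filtered on $\V$, and so are its adjoint $L_1$ and the operator $\theta$. It follows that the contragredient of a filtered module is a filtered module.

\begin{lm}\label{basic}
\begin{enumerate}
\item[(a)] On a filtered irreducible module, the eigenvalues of a splitting at level $n$ are $O(\sqrt n+1)$.
\item[(b)] Every irreducible module can be made into a filtered module.
\item[(c)] $\cbf\in F^0\V$. Hence all $L_n$ and all coordinate changes are filtered on filtered modules.
\end{enumerate}
\end{lm}

\begin{proof}
(a) Theorem \ref{span} gives the lower bound. Applied to the contragredient, it gives the upper bound.

(b) Choose $0\neq w\in\M(0)$, and let $F^s\M$ be spanned by the $a_mw$ with $a\in F^s\V$. A vector $b_ka_mw$ is a linear combination of the vectors $(b_{(j)}a)_{k+m}w$ \cite[Prop.~4.5.7]{LL04}. So this family is compatible with the action of $\V$, and it exhausts $\M$. The intersection $\bigcap_sF^s\M$ is a submodule.

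If this submodule is non-zero, then $w=v_0w$ for some $v\in F^1\V^{\leq n}$. The $r$-th power $v^{*r}$ for Zhu's product lies in $F^r\V^{\leq rn}$, and its zero mode fixes $w$. But $F^r\V^{\leq rn}=0$ for large $r$, by (a) for $\V$. So the intersection is zero, and we can regularize.

(c) We must show that $(\cbf,v)=0$ for $v\in F^{>0}\V(2)$. Replacing $v$ by $v-\frac12L_{-1}L_1v$, we may assume $L_1v=0$. Since $L_2v=(\cbf,v)\id$, the vector $u=v-\frac1{12}(\cbf,v)\id$ satisfies $L[0]u=2u$. By (b), the operator $v_0$ is nilpotent on each weight space of each $\M_i$. Hence $\chi_i(u,\tau)=-\frac1{12}(\cbf,v)\chi_i(\id,\tau)$. Theorem \ref{modular}(a), applied to $u$ and to $\id$, gives $(\cbf,v)(\tau^2-1)\chi_0(\id,-1/\tau)=0$.
\end{proof}

\section{Filtered tensor products}\label{tensor}

The goal of this section is to choose the filtrations of the modules so that all conformal blocks are filtered.

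\subsection*{The monoidal structure}

For a module $\W$, let $\mc E_\W$ be the intertwining operator of type $\binom{\V}{\W'\,\W}$ obtained from $Y_\W$ by skew-symmetry and adjunction. It induces the evaluation $\ev_\W:\W'\boxtimes\W\to\V$. The matrix coefficients of $\mc E_\W$ are those of $Y_\W$, composed with exponentials of $L_{\pm1}$. So $\mc E_\W$ is filtered if $\W$ is a filtered module.

We write $\mc Y$ for the canonical intertwining operator into any fusion product. For filtered modules $\W,\X$, consider the span of the coefficients of all $\mc Y(w,z)x$ with $w\in F^t\W$, $x\in F^{s-t}\X$ and $t\in\Rb$. Call it $F^s(\W\boxtimes\X)$.

\begin{lm}\label{monoidal}
After regularization, $\W\boxtimes\X$ is a filtered module. The evaluations are filtered, and so are tensor products of filtered morphisms. The associativity, unit and braiding isomorphisms and their inverses are filtered.
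\end{lm}

\begin{proof}
The family $F^s$ is exhaustive. By the commutator formula it is compatible with the action of $\V$. So $\mathbb K=\bigcap_sF^s(\W\boxtimes\X)$ is a submodule, and we have to show that it is zero. Let
\begin{align*}
e:(\X'\boxtimes\W')\boxtimes(\W\boxtimes\X)\to\V
\end{align*}
be the composite of $\ev_\W$ and $\ev_\X$. Its four-point function is an analytic continuation of
\begin{align*}
\big(\id,\ \mc E_\X(x',z_1)\,Y_\X\big(\mc E_\W(w',z_2)w,z_3\big)x\big).
\end{align*}
This vanishes identically when $x',w',w,x$ have positive total degree. Now expand it in the bracketing used for $e$. Every coefficient vanishes, so $e$ kills $(\X'\boxtimes\W')\boxtimes\mathbb K$. By rigidity of $\mc C$, the pairing $e$ is non-degenerate. Hence $\mathbb K=0$.

By construction, a morphism out of an iterated fusion product is filtered if and only if the corresponding composite of intertwining operators has vanishing matrix coefficients in positive total degree. This condition is preserved by analytic continuation. The remaining claims follow.
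\end{proof}

\subsection*{The vacuum summand}

Let $p$ denote the projection of a module onto the sum of its submodules isomorphic to $\V$. Other irreducible modules may also contain vectors of weight zero, so the next lemma does not follow from the grading.

\begin{lm}\label{vacuum}
For every filtered module $\W$, the projection $p$ is filtered on $\W_{[0]}$.
\end{lm}

\begin{proof}
Let $y\in F^s\W_{[0]}$ and $y'\in F^t\W'_{[0]}$ with $s+t>0$. We show that $\bk{y',py}=0$.

For a module $\T$ and $f\in\End(\W\boxtimes\T)$, put $\hat f=(\ev_\W\boxtimes1)(1\boxtimes f):\W'\boxtimes(\W\boxtimes\T)\to\T$. For a weight $h$, let $u_\alpha,u^\alpha$ be dual bases of $\T_{[h]}$ and $\T'_{[h]}$, and define
\begin{align*}
t_h(f)=\sum_\alpha\bk{u^\alpha,\hat f\,\mc Y(y',3)\mc Y(y,2)u_\alpha}.
\end{align*}
This is linear in $f$ and has three further properties.
\begin{enumerate}
\item[(i)] If $\T$ and $f$ are filtered, then $t_h(f)=0$. To see this, take the $u_\alpha$ to be eigenvectors of a splitting.
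\item[(ii)] Write $\T=\bigoplus_m\M_m\otimes N^m$, and let $f^m\in\End(\W\boxtimes\M_m)$ be the partial trace over $N^m$ of the $m$-th diagonal block of $f$. Then $t_h(f)=\sum_mt_h(f^m)$, by naturality.
\item[(iii)] $t_h(p\boxtimes1)=\bk{y',py}\dim\T_{[h]}$. This follows from associativity and from $\mc E_\W(y',z)py=\bk{y',py}\id$.
\end{enumerate}

Filter all irreducible modules by Lemma \ref{basic}(b). Take $\T=\M_k\boxtimes\M_l$, and let $f_{kl}$ be the double braiding of $\W$ with $\M_k$, tensored with the identity of $\M_l$. By Lemma \ref{monoidal} it is filtered.

We now use the handle slide identity of graphical calculus (cf.\ \cite[Sec.~3.1]{BK01}). In $f_{kl}^m$, the strand $\M_m$ splits into $\M_k$ and $\M_l$, the first of these encircles $\W$, and the two merge again. Summing over $l$ and over dual bases of vertices, with weight $d_l/d_m$, resolves the identity of $\M_k'\boxtimes\M_m$. So $\sum_ld_lf_{kl}^m$ is $d_m$ times a closed $\M_k$-loop around $\W$, disjoint from the strand $\M_m$. By modularity, the sum of these loops with weights $d_k$ is $\dim\mc C\cdot p$. Thus
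\begin{align*}
\sum_{k,l}d_kd_l\,f_{kl}^m=d_m\dim\mc C\cdot(p\boxtimes1).
\end{align*}
Together with (i)--(iii), this gives
\begin{align*}
\bk{y',py}\,\dim\mc C\,\sum_md_m\dim(\M_m)_{[h]}=0\qquad\text{for every }h.
\end{align*}
We have $\dim\mc C\neq0$. By Theorem \ref{modular}, $\sum_md_m\chi_m(\id,\tau)=\chi_0(\id,-1/\tau)/S_{00}$ is not the zero function. So the last sum is non-zero for some $h$.
\end{proof}

We say that a morphism has degree at least $s$ if it maps each $F^t$ into $F^{t+s}$.

\begin{lm}\label{split}
Choose a filtration of each $\M_i$. Then the evaluations and coevaluations of the $\M_i$ are filtered. For every filtered module $\W$, degree defines a filtration of $\Hom(\M_i,\W)$, and
\begin{align*}
\bigoplus_i\M_i\otimes\Hom(\M_i,\W)\longrightarrow\W
\end{align*}
is an isomorphism of filtered modules.
\end{lm}

\begin{proof}
For a filtered module $\T$, the map $f\mapsto f(\id)$ identifies $\Hom(\V,\T)$ with $p\T_{[0]}$ and preserves degrees. Transposition identifies $\Hom(\T,\V)$ with $p\T'_{[0]}$ in the same way. By Lemma \ref{vacuum}, $p\T_{[0]}$ is a filtered direct summand of $\T_{[0]}$. Hence $\Hom(\V,\T)$ and $\Hom(\T,\V)$ carry dual filtrations.

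Let $\M=\M_i$. Choose $x\in F^s\M(0)$ and $x'\in F^{-s}\M'(0)$ with $\bk{x',x}=1$. The weight zero component $u$ of $\mc Y(x',1)x$ lies in $F^0(\M'\boxtimes\M)$, and $\ev_\M(u)\neq0$. So $pu$ is a non-zero vector in $F^0$. Since $\Hom(\V,\M'\boxtimes\M)$ is one-dimensional, all its elements are filtered. Composing with braidings, we see that all four duality morphisms of $\M$ are filtered.

Put $\T=\M'\boxtimes\W$. The duality morphisms now give degree-preserving isomorphisms $\Hom(\M,\W)\simeq\Hom(\V,\T)$ and $\Hom(\W,\M)\simeq\Hom(\T,\V)$. They match the composition pairings up to a non-zero factor. So $\Hom(\M,\W)$ and $\Hom(\W,\M)$ have dual bases of opposite degrees. These bases give a filtered inverse of the displayed map.
\end{proof}

In particular, two filtrations of an irreducible module differ by a shift of degree.

\begin{thm}\label{blocks}
The modules $\M_i$ can be filtered in such a way that $\M_0$ has the given filtration, each $\M_i'$ is isomorphic to some $\M_j$ as a filtered module, and every conformal block on every pointed compact Riemann surface is filtered.
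\end{thm}

\begin{proof}
Start with any filtrations extending that of $\M_0$. By Lemmas \ref{monoidal} and \ref{split}, the spaces $N_{ij}^k=\Hom(\M_k,\M_i\boxtimes\M_j)$ are filtered, and the associativity maps
\begin{align*}
\bigoplus_mN_{ij}^m\otimes N_{mk}^l\simeq\bigoplus_nN_{jk}^n\otimes N_{in}^l
\end{align*}
are isomorphisms of filtered spaces. Passing to associated graded spaces gives a semisimple monoidal category. It is rigid, because the duality morphisms are filtered. So it is a fusion category with graded multiplicity spaces.

The grading operators of these spaces commute with the associativity maps. In other words, they form a $2$-cocycle in the Davydov--Yetter complex of the identity functor. The cohomology of this complex vanishes in positive degrees \cite[Thm.~2.27]{ENO05}. So there are numbers $s_i$ such that $N_{ij}^k$ is concentrated in degree $s_i+s_j-s_k$. We may take them real, and necessarily $s_0=0$.

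Shift the filtration of $\M_i$ down by $s_i$. Then every non-zero morphism $\M_i\boxtimes\M_j\to\M_k$ has degree exactly $0$. The evaluation $\M_i'\boxtimes\M_i\to\V$ also has degree exactly $0$ when $\M_i'$ has the dual filtration. This proves the claim about $\M_i'$.

By Lemma \ref{basic}(c), all conformal blocks on a sphere with three marked points are now filtered, for any local coordinates. By Theorem \ref{sew}, any conformal block is a sum of convergent series whose terms are contractions of such blocks with tensors $\Omega_{\M_i,n}$. These tensors lie in $F^0$.
\end{proof}

We use these filtrations from now on, and write $D$ for a splitting of any of them.

\section{Inserting a filtration along a curve}\label{lines}

Let $\phi$ be a conformal block on a pointed compact Riemann surface, with irreducible modules at the marked points. Let $w$ lie in $F^0$ of their tensor product. Let $\gamma$ be an analytic simple closed curve that avoids the marked points, with a chosen side.

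Choose a \textbf{collar}, that is, a holomorphic coordinate $\xi$ mapping a neighborhood of $\gamma$ free of marked points onto $\{\rho^{-1}<|\xi|<\rho\}$. We require that $\gamma=\{|\xi|=1\}$ and that $|\xi|>1$ on the chosen side. Cut along $\gamma$. Close the chosen side by the disc $|\xi|\leq1$ and the other side by the disc $|\varpi|\leq1$, where $\varpi=1/\xi$. The original surface is the sewing of the new one at $q=1$. By Theorem \ref{sew}(b), $\phi=\sum_i\mc S\psi_i$ uniquely. Define
\begin{align}\label{line}
\Ds_\gamma\phi(w)=\sum_i\sum_{n\geq0}\psi_i\big(w\otimes(D\otimes1)\Omega_{\M_i,n}\big),
\end{align}
where $D$ acts at the point $\xi=0$.

\begin{pp}\label{lineprop}
\begin{enumerate}
\item[(a)] The series \eqref{line} converges. It vanishes for $w\in F^{>0}$. It depends only on the isotopy class of $\gamma$, with its chosen side, in the complement of the marked points. It changes sign when the side is changed. It is holomorphic when the surface and $\phi$ vary holomorphically.
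\item[(b)] Suppose that $\phi=\mc S\psi$ is obtained by sewing with a module $\M$ along a neck disjoint from $\gamma$. Then
\begin{align*}
\Ds_\gamma\phi(w)=\sum_nq^n\,\Ds_\gamma\psi(w\otimes\Omega_{\M,n}),
\end{align*}
with locally uniform convergence in families.
\item[(c)] Let $\Sigma$ be a compact subsurface with boundary curves $\gamma_1,\dots,\gamma_k$, each with $\Sigma$ on its chosen side. Let $D_\Sigma$ be the sum of the splittings at the marked points in $\Sigma$. Then
\begin{align*}
\Ds_{\gamma_1}\phi(w)+\dots+\Ds_{\gamma_k}\phi(w)+\phi(D_\Sigma w)=0.
\end{align*}
\end{enumerate}
\end{pp}

\begin{proof}
Cut along any finite number of disjoint collars. Consider the multiple sewing series, with $D$ inserted at one of them. The blocks on the cut surface are filtered, and $w$ and the canonical tensors lie in $F^0$. So no term changes when we add a raising operator to $D$, and every term vanishes if $w\in F^{>0}$.

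We may therefore choose the splitting to suit the norms of Proposition \ref{absolute}. By John's theorem, the norm on $\M_i(n)$ is within a factor $\sqrt{\dim\M_i(n)}$ of a Hilbert norm. The orthogonal splitting for that Hilbert norm has operator norm $e^{o(n)}$, by Lemma \ref{basic}(a). Proposition \ref{absolute} then shows that the multiple series converges absolutely and locally uniformly. For one collar this gives the convergence of \eqref{line}. For two collars it gives (b), by changing the order of summation.

The sign rule holds because $(D\otimes1)\Omega_{\M,n}=(1\otimes D^{\mathrm t})\Omega_{\M,n}$ and $-D^{\mathrm t}$ is a splitting of $\M'$.

For (c), cut along all the $\gamma_j$. A block on the cut surface is a sum of products $\psi\otimes\psi'$, where $\psi$ belongs to the part containing $\Sigma$. Apply the filtered functional $\psi'$ to $w\otimes\Omega\otimes\dots\otimes\Omega$. The result is a vector $u\in F^0$ in the domain of $\psi$. The corresponding term of the left side of (c) is $\psi(D_{\mathrm{tot}}u)$, where $D_{\mathrm{tot}}$ is the total splitting. It vanishes because $D_{\mathrm{tot}}F^0\subset F^{>0}$.

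Taking $\Sigma$ to be an annulus, we see that disjoint isotopic curves give the same value. Any two isotopic curves, with any collars, are joined by a chain of such pairs. This gives isotopy invariance, and it defines $\Ds_\gamma$ for non-analytic curves.

Finally, a collar in one fiber of a holomorphic family extends, after shrinking, to the nearby fibers. Indeed, an annulus in a fiber has a Stein neighborhood, to which $\xi$ extends. By Theorem \ref{sew}(b) the $\psi_i$ are then holomorphic, and so is \eqref{line}.
\end{proof}

\section{Filtrations are split by currents}\label{current}

\begin{thm}\label{noether}
There is $J\in F^0\V(1)$ such that $J_{(0)}-D$ is raising on $\V$.
\end{thm}

On each $\V(n)$, the operator $J_{(0)}$ then preserves the filtration and acts on $F^s/F^{>s}$ as the scalar $s$. So it is itself a splitting, and Theorem \ref{C} follows.

\begin{proof}
\emph{Step 1: three lines in genus two.} Take two copies of $\Pb^1$, with coordinates $\zeta$ and $\zeta'$. On the second, mark $(y_1,y_2,y_3)=(0,3,6)$. On the first, mark points $x_j$ near $y_j$, and mark $\infty$ with the coordinate $1/\zeta$. All points carry $\V$. The product of the two vacuum correlation functions is a conformal block. Using discs of radius one, sew it along
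\begin{align*}
(\zeta-x_j)(\zeta'-y_j)=e^{2\pi\im\tau_j}\qquad(j=1,2,3).
\end{align*}
Call the resulting genus two block $\Theta$. Let $\Theta_{jk}$ be the genus one block obtained by sewing only the necks $j$ and $k$.

When $x_j=y_j$ and $\tau_j=\im$, the upper half of the first sphere and the lower half of the second form a pair of pants. Deform it slightly so that it misses the marked point $\infty$. Its boundary curves are $\gamma_{12},\gamma_{23},\gamma_{31}$, where $\gamma_{jk}$ passes through the necks $j,k$ and avoids the third neck. Transport these curves continuously as the parameters vary. For $b\in F^0\V$ inserted at $\infty$, Proposition \ref{lineprop}(c) gives
\begin{align}\label{pants}
\Ds_{\gamma_{12}}\Theta(b)+\Ds_{\gamma_{23}}\Theta(b)+\Ds_{\gamma_{31}}\Theta(b)=0.
\end{align}

Define
\begin{align*}
\Lambda_{jk}(x_j,x_k;b)=\int_\im^{\im+1}\!\!\int_\im^{\im+1}\Ds_{\gamma_{jk}}\Theta_{jk}(b)\,d\tau_j\,d\tau_k.
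\end{align*}
By Proposition \ref{lineprop}(b), $\Ds_{\gamma_{12}}\Theta(b)$ is a power series in $e^{2\pi\im\tau_3}$. Its constant term has the vacuum inserted at $x_3$ and $y_3$, so it equals $\Ds_{\gamma_{12}}\Theta_{12}(b)$. The same applies to the other two terms of \eqref{pants}. Integrating \eqref{pants} over all three $\tau_j$, we get
\begin{align*}
\Lambda_{12}(x_1,x_2;b)+\Lambda_{23}(x_2,x_3;b)+\Lambda_{31}(x_3,x_1;b)=0.
\end{align*}
Write $\Lambda=\Lambda_{12}$, and let $\partial_1$ be the derivative in $x_1$. It follows that $\partial_1\Lambda(0,t;b)$ is independent of $t$ for $t$ near $3$.

This functional of $b$ vanishes on $F^{>0}\V$, and the form is non-degenerate on $F^0/F^{>0}$. So there are vectors $J_n\in F^0\V(n)$ with
\begin{align}\label{defJ}
\partial_1\Lambda(0,t;b)=\sum_n(J_n,b)\qquad(b\in F^0\V).
\end{align}

\emph{Step 2: a second insertion.} Let $a\in F^s\V(m)$ and $b\in F^{-s}\V(m)$. Define $\Lambda(x_1,x_2;a,z;b)$ as before, with $a$ inserted at a point $z$ of the first sphere. It is a multivalued holomorphic function on the set where $|x_1-x_2|>2$ and $|z-x_j|>1$. We start from the branch where $x_2-x_1$ is near $3$, the curve $\gamma_{12}$ is the translate of the one above, and $z$ is far away.

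For $x_1=0$ and large $|z|$, this configuration is obtained from that of Step 1 by sewing on a sphere with marked points $0,z,\infty$. The neck is a large circle, disjoint from $\gamma_{12}$. Let $b_n\in\V(n)$ be the vector representing the functional $(b,Y(a,z)\,\cdot\,)$. It lies in $F^0$. Proposition \ref{lineprop}(b) and \eqref{defJ} give
\begin{align*}
\partial_1\Lambda(0,t;a,z;b)=\sum_n(J_n,b_n)=\sum_n(b,Y(a,z)J_n).
\end{align*}
This also holds with $b$ replaced by any vector of $F^{-s}\V$.

Translation of the first sphere by $-x$ changes the coordinate at $\infty$, and replaces $b$ by $e^{xL_1}b$. So for $|x|$ larger than some $R$, skew-symmetry gives
\begin{align*}
\partial_1\Lambda(x,x+t;a,0;b)=\sum_n\big(e^{xL_1}b,Y(a,-x)J_n\big)=\sum_n(b,Y(J_n,x)a)=:f(x).
\end{align*}
The $n$-th term of $f$ is a multiple of $x^{-n}$. The identity $\partial_1\Lambda=f(x_1)$ holds on an open set of points $(x_1,x_2)$. It therefore persists along every path with $z=0$ and $|x_1|>R$.

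\emph{Step 3: monodromy.} Move $x_2$ very far away, and then let $x_1$ run once around a circle $|x_1|=R'>R$. By Step 2, the function $\Lambda$ changes by
\begin{align*}
\oint f(x)\,dx=2\pi\im\,(b,(J_1)_{(0)}a).
\end{align*}

In the space of triples $(x_1,x_2,z)$, this loop is homotopic to the loop in which $x_1,x_2$ are fixed and $z$ runs once around $x_1$. Along the second loop the torus does not change, and the path of $z$ has intersection number $\pm1$ with $\gamma_{12}$. Apply Proposition \ref{lineprop}(c) to a thin annulus containing $z$. It shows that each crossing changes $\Ds_{\gamma_{12}}\Theta_{12}(a\otimes b)$ by $\pm\Theta_{12}(Da\otimes b)$, according to the sign of the crossing. Integration over $\tau_1,\tau_2$ extracts the constant term of $\Theta_{12}(Da\otimes b)$, which is $(b,Da)$.

Hence $(b,Da)=(b,J_{(0)}a)$ with $J=\pm2\pi\im J_1$, where the sign does not depend on $a$ or $b$. Since $(F^{-s})^\perp=F^{>s}$, the operator $J_{(0)}-D$ is raising.
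\end{proof}

\section{Closed orbits}\label{orbits}

We set up the invariant theory so that it applies to both chiral and full theories.

Let $\Hb=\bigoplus_\lambda\Hb(\lambda)$ be an orthogonal direct sum of finite-dimensional spaces with non-degenerate symmetric bilinear forms. Each summand has a real \textbf{size}. We assume that the sum $\Hb^{\leq N}$ of the summands of size at most $N$ is finite-dimensional. Let $C$ be a trilinear form on $\Hb$. A \textbf{product} of $a$ and $b$ is a vector representing $C(a,b,\cdot)$ on some $\Hb(\lambda)$. A filtration is \textbf{admissible} if $(F^s)^\perp=F^{>-s}$ and $C$ is filtered. A \textbf{derivation} is a grading-preserving skew-adjoint operator that annihilates $C$. Consider two conditions.
\begin{enumerate}
\item[(G1)] There is $N_0$ such that each summand of size greater than $N_0$ is spanned by products of vectors of smaller size.
\item[(G2)] For every admissible filtration, with splitting $D$, there is a derivation $X$ such that $X-D$ is raising.
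\end{enumerate}

Let $O_N$ be the product of the orthogonal groups of the summands of $\Hb^{\leq N}$. Let $C_N$ be the restriction of $C$ to $\Hb^{\leq N}$, and $G_N\subset O_N$ its stabilizer. Let $G$ be the group of grading-preserving isometries of $\Hb$ that fix $C$. Under (G1), restriction embeds the groups $G_N$ in $O_{N_0}$ as a decreasing chain of closed subgroups. So $G_N=G$ for large $N$, and $\Lie G$ is the space of derivations.

\begin{pp}\label{closed}
If {\rm(G1)} and {\rm(G2)} hold, then the orbit $O_NC_N$ is closed for all large $N$.
\end{pp}

\begin{proof}
Suppose that it is not closed for infinitely many $N$. Let $T$ be a maximal torus of $G$, and $\mathfrak t$ the real span of its cocharacters. We use the equivariant form of the Hilbert--Mumford criterion \cite[Cor.~4.5]{Kem78}, \cite{Lun75}. For each such $N$, it gives a one-parameter subgroup of $O_N$ that commutes with $T$, does not fix $C_N$, and has a limit on $C_N$ at $0$. Its generator $D_N$ defines a $T$-stable admissible filtration of $\Hb^{\leq N}$.

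All traces below are taken on $\Hb^{\leq N_0}$. Subtracting an element of $\mathfrak t$ from $D_N$ keeps the filtration admissible. So we may assume $\Tr(D_Nh)=0$ for all $h\in\mathfrak t$. If $D_N$ vanished on $\Hb^{\leq N_0}$, then (G1) would give $\Hb^{\leq N}=F^0$. This would force $D_N=0$, and the original one-parameter subgroup would fix $C_N$. So we may rescale to have $\Tr(D_N^2)=1$.

By (G1), the eigenvalues of $D_N$ on a fixed summand are bounded below uniformly in $N$. They are symmetric about $0$, so they are bounded. Fix a Hermitian metric on each summand for which the weight spaces of $T$ are orthogonal. Choose orthonormal bases of weight vectors adapted to the filtrations. Along a diagonal subsequence, these bases and the degrees of their vectors converge on every summand.

The limit defines a $T$-stable filtration of $\Hb$, with a splitting $D$ that commutes with $T$. The vanishing of $C$ and of the bilinear form in positive total degree passes to the limit. So does the symmetry of the eigenvalues. Hence the limit filtration is admissible. Moreover,
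\begin{align*}
\Tr(D^2)=1,\qquad\Tr(Dh)=0\quad(h\in\mathfrak t).
\end{align*}

By (G2), there is $X\in\Lie G$ with $X-D$ raising. This remains true when we replace $X$ by its $T$-invariant component, and then by its semisimple part. Now $X\in\Lie T$, because $T$ is maximal. The eigenvalues of $X$ are real, so $X\in\mathfrak t$. But $\Tr(DX)=\Tr(D^2)=1$, a contradiction.
\end{proof}

We also recall two classical facts. First, the $O_N$-invariant polynomials of a trilinear form are generated by its complete contractions along connected trivalent graphs, with a summand assigned to each edge (Weyl). Finitely many of these suffice (Hilbert). Second, two forms have the same invariants if and only if their orbit closures contain the same closed orbit.

\section{Reconstruction of vertex operator algebras}\label{recon}

For a VOA $\U$, take the summands $\U(n)$, of size $n$, and the form $C_\U(a,b,c)=(c,Y(a,1)b)$. The products are the vectors $a_{(k)}b$, and admissibility has the same meaning as in Section \ref{filt}. For $J\in\U(1)$, the operator $J_{(0)}$ is a derivation. A strongly rational $\V$ satisfies (G1) by Theorem \ref{span} and (G2) by Theorem \ref{noether}.

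\begin{lm}\label{graphs}
The numbers $\dim\U(n)$ are determined by $Z_{\U,1}$. A complete contraction of $C_\U$ along a connected graph with first Betti number $g$ is determined by $Z_{\U,g}$. In both cases the formula does not depend on $\U$.
\end{lm}

\begin{proof}
Call a bilinear operation \emph{elementary} if it is a linear combination, with coefficients independent of $\U$, of the operations $(L_1^iu)_{(k)}L_1^ju'$ and $(L_1^iu')_{(k)}L_1^ju$. The operation $(u,u')\id=(\theta u)_nu'$ on $\U(n)$ is elementary. By skew-symmetry and invariance of the form, $C_\U$ defines an elementary operation whichever of its three slots is taken as the output.

Cut one edge of the graph, and join its two halves at a new root vertex that carries the bilinear form. Choose a spanning tree and orient it towards the root. The contraction, times $\id$, becomes an iterated elementary operation applied to $g$ canonical tensors $\Omega_n\in\U(n)\otimes\U(n)$. The number $\dim\U(n)$ has the same form, with $g=1$.

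The commutator formula moves all the operators $L_1$ onto the legs of the canonical tensors. The relation
\begin{align*}
(L_1\otimes1)\Omega_n=(1\otimes L_{-1})\Omega_{n-1},
\end{align*}
its mirror image and induction on $n$ then replace them by operators $L_{-1}$. These act on vertex operators as derivatives. Finally, iterated products are iterated residues of the correlation functions that form the coefficients of $Z_{\U,g}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Choose $N\geq2d$ such that $G_N=G$ and the orbit of $C_{\V,N}$ is closed. Choose $g\geq1$ at least as large as the Betti numbers of a finite generating set of contractions. Suppose that $Z_{\U,g}=Z_{\V,g}$. Setting some $q_j$ to zero gives equality in all lower genera. By Lemma \ref{graphs}, $\dim\U(n)=\dim\V(n)$ for all $n$. Identify $\U^{\leq N}$ with $\V^{\leq N}$ by a graded isometry. Then $C_{\U,N}$ and $C_{\V,N}$ have the same invariants.

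\emph{Step 1: the two forms lie in one orbit.} The orbit of $C_{\V,N}$ is the closed orbit in the closure of $O_NC_{\U,N}$. We use the Hilbert--Mumford criterion \cite[Thm.~1.4]{Kem78}. After changing the identification, it gives a one-parameter subgroup $\lambda$ of $O_N$ with $\lim_{t\to0}\lambda(t)C_{\U,N}=C_{\V,N}$.

This subgroup fixes $C_{\V,N}$, so it lies in $G$. Its generator $D$ defines an admissible filtration of $\V$. Take $J$ as in Theorem \ref{noether}, and replace it by its component in $\ker D$. Then $J_{(0)}=D$ on $\V$.

Let $X$ be the zero mode of the same vector $J$, computed in $\U$. The forms $C_{\U,N}$ and $C_{\V,N}$ agree in total degree $\geq0$, so $X-D$ is raising on $\U^{\leq N}$. Hence $uXu^{-1}=D$ for some $u$ in the unipotent radical of the parabolic subgroup of $\lambda$. Since $X$ annihilates $C_{\U,N}$, the form $uC_{\U,N}$ is fixed by $\lambda$. Also $\lambda(t)u\lambda(t)^{-1}\to1$. Therefore
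\begin{align*}
uC_{\U,N}=\lim_{t\to0}\lambda(t)uC_{\U,N}=C_{\V,N}.
\end{align*}

\emph{Step 2: extension to all weights.} We may now assume that all products within $\V^{\leq N}$ agree with those of $\U$. Since $N\geq2d$, the modes of the elements of $\E$ have the same commutation relations in $\U$ and in $\V$. The number $(\id,x\id)$, for a product $x$ of such modes, is computed by moving annihilation operators to the right. So it is the same in both algebras.

Suppose that a linear combination $x$ of such products kills $\id$ in $\U$. Then $(\id,yx\id)=0$ in $\V$ for every product $y$. The span of $\E$ is $\theta$-stable and generates $\V$, so $x\id=0$ in $\V$. Thus $x\id_\U\mapsto x\id_\V$ is a well-defined graded map from a subspace of $\U$ onto $\V$. By the equality of dimensions, it is a bijection $\U\to\V$. It intertwines the generating fields, so it is an isomorphism of vertex algebras.

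It remains to compare conformal vectors. Under this isomorphism, their difference $\delta$ satisfies $\delta_{(1)}=0$. It also satisfies $L_1\delta=0$, because $L_1$ is the adjoint of $L_{-1}$ and the isomorphism is an isometry in low weights. By skew-symmetry, $0=\delta_{(1)}\cbf=2\delta$.
\end{proof}

\begin{co}
Let $\V$ be strongly rational. Then $\Aut(\V)$ is reductive, and $\V^{\Aut(\V)}$ is spanned by the coefficients of the vectors $\Omega_{n_1}(w_1,z_1)\cdots\Omega_{n_g}(w_g,z_g)\id$.
\end{co}

\begin{proof}
The last paragraph of the previous proof shows that $G=\Aut(\V)$. The stabilizer of a point with closed orbit is reductive, by Matsushima's criterion.

The listed coefficients are clearly $G$-invariant. Conversely, let $v\in\V^{\leq N}$ be $G$-invariant, with $N$ large. The map $oC_N\mapsto ov$ is regular and equivariant on the closed orbit. By reductivity of $O_N$, it extends to an equivariant polynomial map on the space of trilinear forms. By Weyl's theorem, $v$ is a combination of contractions with one free leg. Now repeat the proof of Lemma \ref{graphs}, with the root at that leg.
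\end{proof}

\begin{eg}\label{counter}
Rationality cannot be dropped from Theorem \ref{A}. Let $\mathfrak g=\mathfrak{sl}_2\ltimes\mathfrak{sl}_2^*$, with the invariant form $B$ given by the duality pairing. Let $\V_t$ be the universal affine vertex algebra for the bracket $t[\cdot,\cdot]$ and the form $B$. Adding a multiple of the Killing form to $B$ keeps it non-degenerate. So $\V_t$ has a Sugawara conformal vector for every $t$ \cite{FSt94}. The algebra $\V_0$ is the Heisenberg VOA of rank $6$.

For $t\neq0$, scaling $\mathfrak{sl}_2$ by $t$ and its dual by $t^{-1}$ gives an isomorphism $\V_t\simeq\V_1$. It has determinant one on each weight space. So the Gram determinants, which are polynomials in $t$, are non-zero constants. Thus every $\V_t$ is self-dual. The coefficients of $Z_{\V_t,g}$ are polynomial in $t$ and constant for $t\neq0$. Hence $\V_1$ and $\V_0$ have the same partition functions in all genera. They are not isomorphic, because only one of them has an abelian weight one Lie algebra.
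\end{eg}

\section{Reconstruction of full conformal field theories}\label{full}

Let $\V^L,\V^R$ be strongly rational. By a \textbf{rational full CFT} we mean a full field algebra $\Hb$ over $\V^L\otimes\V^R$ in the sense of Huang and Kong \cite{HK07}, with a non-degenerate symmetric invariant form normalized by $(\id,\id)=1$. Thus $\Hb=\bigoplus\Hb(h,\bar h)$ is a finite direct sum of irreducible $\V^L\otimes\V^R$-modules containing $\V^L\otimes\V^R$. Its product $\mathbb Y(a;z,\bar z)b$ is an intertwining operator, and is associative and commutative. We do not require modular invariance. The hypothesis of Theorem \ref{B} is
\begin{align}\label{chiral}
\bigoplus_h\Hb(h,0)=\V^L,\qquad\bigoplus_{\bar h}\Hb(0,\bar h)=\V^R.
\end{align}
It holds for unitary theories when $\V^L,\V^R$ are the full chiral algebras. It also holds for many non-unitary theories, such as the Lee--Yang model.

Put $C(a,b,c)=(c,\mathbb Y(a;1,1)b)$. Sewing one three-point sphere for each vertex of a connected trivalent graph $\Gamma$ gives the series
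\begin{align*}
Z_\Gamma=\sum_{(h_e,\bar h_e)}\Gamma(C;h_\bullet,\bar h_\bullet)\prod_eq_e^{h_e}\bar q_e^{\,\bar h_e}.
\end{align*}
Here the coefficient is the contraction of $C$ along $\Gamma$, with $\Hb(h_e,\bar h_e)$ on the edge $e$. These series are the expansions of the partition functions at the maximally degenerate curves. We say that two theories have the same partition functions if all the $Z_\Gamma$ agree, and so do the torus partition functions $\sum\dim\Hb(h,\bar h)\,q^h\bar q^{\bar h}$.

\begin{proof}[Proof of Theorem \ref{B}]
Give $\Hb(h,\bar h)$ the size $h+\bar h$. Condition (G1) holds because $\Hb$ is spanned by creation modes of finitely many chiral fields applied to finitely many vectors.

We check (G2). By \eqref{chiral}, an admissible filtration $F$ of $\Hb$ restricts to admissible filtrations of $\V^L$ and $\V^R$. Let $J$ and $\bar J$ be the currents given by Theorem \ref{noether}. Then $J_{(0)}+\bar J_{(0)}$ is a derivation of $\Hb$ that preserves $F$. Let $\Hb^\mu$ be the sum of its generalized eigenspaces with eigenvalue of real part $\mu$. The operator $X$ that acts on $\Hb^\mu$ as $\mu$ is again a derivation, and
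\begin{align*}
\widetilde F^s=\bigoplus_\mu F^{s+\mu}\cap\Hb^\mu
\end{align*}
is an admissible filtration. On $\V^L$ and $\V^R$ it is concentrated in degree $0$. So the $\widetilde F^s$ are $\V^L\otimes\V^R$-submodules. Since $\Hb$ has finite length, there is a largest $s$ with $\widetilde F^s\neq0$.

If $s>0$, the product of any two vectors of $\widetilde F^s$ vanishes. This is impossible. Indeed, by associativity and commutativity, the annihilator of a non-zero vector is a proper graded ideal. But a non-zero graded ideal meets $\Hb(0,0)=\Cb\id$, by non-degeneracy of the form. So $s\leq0$. By self-duality, $\widetilde F$ is concentrated in degree $0$. Hence $X$ is a splitting of $F$, and (G2) holds.

Now let $\Hb$ and $\widetilde\Hb$ have the same partition functions. Their summands have the same dimensions, and their truncated forms have the same invariants. For large $N$, both orbits are closed by Proposition \ref{closed}, so they coincide. Thus the set $I_N$ of graded isometries $\Hb^{\leq N}\to\widetilde\Hb^{\leq N}$ that match the trilinear forms is non-empty. It is a torsor under $G_N=G$. So the restriction maps $I_{N+1}\to I_N$ are bijective for large $N$, and we obtain an isomorphism $\Hb\to\widetilde\Hb$ of full field algebras. By \eqref{chiral} it matches the chiral algebras. By the last paragraph of the proof of Theorem \ref{A}, it matches the conformal vectors.
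\end{proof}

\appendix

\section{Estimates for sewing}\label{est}

Theorem \ref{sew}(a) controls the sum over a basis of each level, but it does not allow us to insert an operator into that sum. The following statement does.

\begin{pp}\label{absolute}
Let $\psi$ be a holomorphic family of conformal blocks with irreducible modules at the marked points. Suppose that the local coordinates at $l$ of these points map disjoint neighborhoods, free of other marked points, onto discs of radius $\rho>1$. Fix a vector $w$ at the remaining points and a compact subset of the base. Then there are constants $C$ and $\vartheta<1$, and norms on the levels of the irreducible modules, with the following properties.
\begin{enumerate}
\item[(a)] For vectors $x_j$ of level $n_j$, uniformly on the compact set,
\begin{align*}
|\psi(w\otimes x_1\otimes\dots\otimes x_l)|\leq C\vartheta^{n_1+\dots+n_l}\|x_1\|\cdots\|x_l\|.
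\end{align*}
\item[(b)] Every $\Omega_{\M,n}$ has projective tensor norm at most $C$.
\end{enumerate}
\end{pp}

\subsection*{A reduction procedure}

A \textbf{word} in an irreducible module $\M$ is an expression $a^1_{m_1}\cdots a^r_{m_r}w$, with $a^j\in\E$ and with $w$ in a fixed basis of $\M(0)$. Its \textbf{length} is $r$. Its \textbf{height} is the largest level of a final segment. We discard words that have a final segment of negative level, since they vanish. A \textbf{monomial} is a word in which all $m_j<0$. Its length is at most its level.

For $a,b\in\E$ we have
\begin{align*}
[a_m,b_k]=\sum_{j\geq0}\binom{m+\wt a-1}{j}(a_{(j)}b)_{m+k}.
\end{align*}
Expand $a_{(j)}b$ by Theorem \ref{span}, and expand its modes in normally ordered products. This gives the following rule.
\begin{enumerate}
\item[$(*)$] Exchanging two adjacent letters of a word of height at most $H$ changes it by a linear combination of other words. In each of these, the two letters are replaced by at most $2d$ letters whose fields have smaller total weight. The new words have height at most $H+C$. The absolute values of their coefficients sum to at most $(H+2)^C$.
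\end{enumerate}
Moving the letters with $m\geq0$ to the right shows that monomials span $\M$.

Consider a conformal block $\psi$, evaluated on tuples $u$ of words, one for each marked point. Suppose that there is an integer $m_0\geq0$ with the following property. For each $a\in\E$, each $m>m_0$ and each point $i$, there is a Ward identity
\begin{align}\label{ward}
\psi(a^{(i)}_{-m}u)=\sum_j\sum_b\sum_{k\geq-m_0}c_{j,b,k}\,\psi(b^{(j)}_ku).
\end{align}
Here the superscript indicates the point at which the mode acts, and $b\in\E\cup\{\id\}$ has $\wt b\leq\wt a$.

Put $A=2d(m_0+1)+1$, and give the letter $a_m$ the \textbf{cost}
\begin{align*}
A\wt a+\min\{\max\{-m,0\},\,m_0+1\}.
\end{align*}
The cost of a tuple is the sum of the costs of its letters. It lies between the total length and a constant times the total length. The extra words in $(*)$ have smaller cost than the original one. By Theorem \ref{span}, there is $n_0$ such that every vector of level $n>n_0$ is a combination of words of cost less than $n$.

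We reduce $\psi(u)$ by applying the first of the following steps that is possible.
\begin{enumerate}
\item[1.] If a word has a letter $a_m$ with $m\geq0$, move its rightmost such letter to the right end. There it is absorbed by $\M(0)$.
\item[2.] If a word has a letter $a_{-m}$ with $m>m_0$, move it to the left end and apply \eqref{ward}.
\item[3.] If a word has level greater than $n_0$, take its shortest final segment of level $n>n_0$. Then $n\leq n_0+m_0$, and this segment has cost at least $n$. Rewrite it in words of cost less than $n$. Only finitely many such rewritings can occur.
\end{enumerate}
Each step produces only tuples of smaller cost, and increases heights by a bounded amount. The procedure ends at \textbf{terminal} tuples, which consist of monomials of level at most $n_0$. There are finitely many of these.

\begin{lm}\label{upper}
Let $\psi$ be a holomorphic family of conformal blocks. Suppose that all the local coordinates map disjoint neighborhoods onto discs of radius greater than $R$, where $R\geq1$. For each compact subset of the base there are $C,K$ such that
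\begin{align*}
|\psi(u_1\otimes u_2\otimes\cdots)|\leq C\prod_jR^{-n_j}(r_j!)^K
\end{align*}
for all monomials $u_j$ of level $n_j$ and length $r_j$.
\end{lm}

\begin{proof}
Choose $R<R_1<R_2$, with $R_2$ less than the radii of the discs. Let $P$ be the divisor of marked points and $\eta_j$ the local coordinates. By \cite[Thm.~2.3]{Gui24}, there is $k_0$ such that $H^1(\mathscr V^{\leq n}\otimes\omega(k_0P))=0$ on all fibers, for all $n\leq d$.

Let $\chi$ be a cut-off function that is supported in the $i$-th disc and equals $1$ on $|\eta_i|\leq R_2$. Put $\sigma_0=a\,\eta_i^{\wt a-1-m}d\eta_i$. The form $\bar\partial\chi\cdot\sigma_0$ has $L^2$-norm $O(R_1^{-m})$. It equals $\bar\partial\sigma_1$ for a smooth section $\sigma_1$ of $\mathscr V^{\leq\wt a}\otimes\omega(k_0P)$ that satisfies the same bound. The bound is uniform on compact sets, because $\bar\partial$ is surjective on every fiber.

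The section $\sigma_1$ is holomorphic on each disc $|\eta_j|<R_2$. The Ward identity of $\chi\sigma_0-\sigma_1$ has the form \eqref{ward}, with $m_0=k_0+d$. Cauchy's estimate gives $|c_{j,b,k}|\leq CR_1^{-m-k}$.

Start the procedure from monomials of total level $n$ and total length $r\leq n$. Every branch ends after $O(r)$ steps. So all words that occur have length and height $O(n+1)$. Weight each tuple by $R_1$ raised to its total level. Then, by $(*)$ and the bound on $c_{j,b,k}$, the weighted coefficients in any one step sum to at most $(n+2)^C$. Hence
\begin{align*}
|\psi(u)|\leq CR_1^{-n}(n+2)^{K_1r}
\end{align*}
for some integer $K_1$. For $\epsilon>0$ we have $(n+2)^{K_1r}\leq(K_1r)!\,\epsilon^{-K_1r}e^{\epsilon(n+2)}$. Also $(K_1r)!\leq C^r\prod_j(r_j!)^{K_1}$, and $B^{r_j}\leq e^Br_j!$ for all $B>0$. Taking $e^\epsilon=R_1/R$ finishes the proof.
\end{proof}

\subsection*{The canonical tensor}

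For an integer $k\geq1$, put $\kappa(z)=z(1+z^k)^{-2/k}$. This function is univalent on the unit disc, and its image contains the disc of radius $4^{-1/k}$. Its Euler vector field is
\begin{align*}
\kappa\,\partial_\kappa=z\,\frac{1+z^k}{1-z^k}\,\partial_z.
\end{align*}
This field is rational and invariant under $z\mapsto1/z$. Its poles are simple and lie at the $k$-th roots of unity.

Let $\M$ be irreducible, with lowest weight $h$. Mark $\Pb^1$ at $0$, at $\infty$ and at the $k$-th roots of unity, with modules $\M'$, $\M$ and $\V$ respectively. The matrix coefficients of products of vertex operators on $\M'$ define a conformal block. Express it in the local coordinates $\kappa(z)$ at $0$ and $\kappa(1/z)$ at $\infty$. Inserting $v\in\V^{\otimes k}$ at the roots of unity gives a functional on $\M'\otimes\M$. We regard it as a series $\Xi(v)=\sum_n\Xi_n(v)$, where $\Xi_n(v)\in\M\otimes\M'$ has total level $n$.

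Given $K$, let $|x|_K$ be the infimum of $\sum_u|c_u|\,(r(u)!)^K$ over all expansions $x=\sum c_uu$ in monomials $u$ of length $r(u)$. Use the same notation for the projective norm on $\M\otimes\M'$.

\begin{lm}\label{lower}
For all $K$ and all $R>4^{1/k}$, we have $\sum_nR^{-n}|\Xi_n(\id^{\otimes k})|_K<\infty$.
\end{lm}

\begin{proof}
Choose $4^{1/k}<R_1<R_2<R$. We use two kinds of Ward identities.

First, the vector field $\kappa\partial_\kappa$ acts by $L_0$ at $0$ and at $\infty$. The Schwarzian correction is holomorphic there, so it does not contribute. Thus
\begin{align}\label{euler}
(n+2h)\,\Xi_n(v)=\Xi_n(\ell v),
\end{align}
where $\ell$ is an operator on $\V^{\otimes k}$ that raises weights by at most $2$.

Second, by Serre vanishing, there is $m_0$ for which the sections that give \eqref{ward} at the roots of unity can be chosen to vanish to order $d$ at $0$ and $\infty$. Such a section acts at these two points by annihilation modes only. Their transposes are creation modes. So \eqref{ward} holds for $\Xi$ and the roots of unity, up to finitely many additional terms $Q\,\Xi(u)$. Each $Q$ is an operator $\sum_{j\geq1}c_jb_{-j}$ on one of the two tensor factors, with $b\in\E$. The sections are holomorphic for $|\kappa|<4^{-1/k}$, so $c_j=O(R_1^j)$.

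Let $f_n$ be the maximum of $|\Xi_n(v)|_K$ over the terminal tuples $v$. For such a $v$ and for $N\geq1$, the vector $\ell^Nv$ has weight at most $kn_0+2N$. By Theorem \ref{span}, it is a combination of tuples of cost at most $C_0\sqrt N$, where $C_0$ does not depend on $N$. Apply the reduction procedure. It expresses $\Xi(\ell^Nv)$ as a finite combination of terms $Q_1\cdots Q_p\,\Xi(v')$, with $v'$ terminal and $p\leq C_0\sqrt N$.

A creation letter multiplies the norm by at most $(n+1)^K$, where $n$ is the resulting level. So \eqref{euler} gives
\begin{align*}
|n+2h|^Nf_n\leq C_N\,(n+1)^{KC_0\sqrt N}\sum_{m=0}^nR_2^m\,f_{n-m}.
\end{align*}
Fix $N\geq KC_0\sqrt N+1$. For large $n$, the sequence $g_n=R_2^{-n}f_n$ then satisfies $g_n\leq\frac Cn\sum_{j<n}g_j$. Hence $g_n$ grows at most polynomially.
\end{proof}

\begin{proof}[Proof of Proposition \ref{absolute}]
We may decrease $\rho$ slightly. Choose $\mu$ with $\rho^{-1}<\mu<1$. Then choose $k$ and $R$ such that
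\begin{align*}
4^{1/k}<R<\mu^{-1}(1-\mu^k)^{2/k}.
\end{align*}
Define $\beta_n:\M\to\M(n)$ by $\bk{\beta_nu,x'}=\bk{u,\mc U(\kappa)x'}$ for $x'\in\M'(n)$. It is the identity on $\M(n)$, and it kills all higher levels. Changing from the coordinates $\kappa(z),\kappa(1/z)$ back to $z,1/z$ gives
\begin{align}\label{omega}
\Omega_{\M,n}=(\beta_n\otimes\beta_n)\,\Xi(\id^{\otimes k}).
\end{align}

The pairing $\bk{u,\mc U(\kappa)x'}$ is a conformal block on a sphere with coordinate $\zeta$. Here $u$ sits at $\infty$ with local coordinate $1/\zeta$, and $x'$ sits at $0$ with local coordinate $\kappa^{-1}(\zeta)$. Sew the point $0$ of one such sphere to each of the $l$ points of $\psi$, with parameters $|q_j|=\rho\mu$. By Theorem \ref{sew}(a), we obtain the holomorphic family of conformal blocks
\begin{align*}
\sum_{n_1,\dots,n_l}q_1^{n_1}\cdots q_l^{n_l}\,\psi(w\otimes\beta_{n_1}u_1\otimes\dots\otimes\beta_{n_l}u_l).
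\end{align*}
The region removed from each sphere lies in $|\zeta|\leq\mu(1-\mu^k)^{-2/k}$. So the new coordinates $1/\zeta$ are defined on disjoint discs of radius greater than $R$. The same holds at the points that carry $w$, after rescaling their coordinates.

Apply Lemma \ref{upper} to this family, and extract Fourier coefficients in the $q_j$. With $\vartheta=(\rho\mu)^{-1}$, we obtain $C$ and $K$ such that
\begin{align*}
|\psi(w\otimes\beta_{n_1}u_1\otimes\dots\otimes\beta_{n_l}u_l)|\leq C\prod_j\vartheta^{n_j}\,\nu(u_j)
\end{align*}
for all monomials $u_j$. Here $\nu(u)=R^{-m}(r!)^K$ for a monomial $u$ of level $m$ and length $r$.

For $x\in\M(n)$, define $\|x\|$ as the infimum of $\sum_u|c_u|\,\nu(u)$ over all expansions $x=\sum c_u\beta_nu$ in monomials of level at most $n$. There are finitely many such monomials and their images span $\M(n)$, so this is a norm. Part (a) holds by construction. Part (b) follows from \eqref{omega} and Lemma \ref{lower}.
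\end{proof}

\end{document}
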